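\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\HH}{\mathsf{HH}}
\newcommand{\HC}{\mathsf{HC}}
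\newcommand{\CC}{\mathsf{CC}}
\newcommand{\vhs}{$\mathsf{VSHS}$}
\newcommand{\power}[1]{[\![#1]\!]}
\newcommand{\laur}[1]{(\!(#1)\!)}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\PGL}{PGL}

\title{Mirror symmetry: from categories to convergent curve counts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Ganatra, Perutz and Sheridan showed that homological mirror symmetry for a
Calabi--Yau manifold implies Hodge-theoretic mirror symmetry over a formal
punctured disc. We show that it implies the analytic statement. Starting from a
mirror defined only over formal Laurent series, we prove that the mirror family,
the quantum product and the mirror isomorphism all converge. If the symplectic
manifold is K\"ahler, homological mirror symmetry for one integral K\"ahler class
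gives an exponential bound on all primary genus-zero Gromov--Witten invariants,
so the big potential converges in all its variables. In the absence of a mirror,
we show that smoothness of the Fukaya category forces the one-variable
Gromov--Witten series to converge and to satisfy algebraic differential
equations. It also forces the category itself to be defined over convergent
Puiseux series, up to Morita equivalence. The Floer-theoretic input has been
established for the relative Fukaya category by Ganatra and Sheridan.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Standing notation}\label{subsec:setup}

Put $\K_A:=\C\laur{Q}$ and $\K_B:=\C\laur{q}$. The letter $\K$ stands for a
finite extension $\C\laur{s}$ of $\K_A$, where $s^m=Q$. The derivation
$\theta:=Q\partial_Q$ extends to $\K$ as $m^{-1}s\partial_s$. We write
$\K_A^{\an}\subset\K_A$ and $\K^{\an}\subset\K$ for the subfields of convergent
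Laurent series, and $\C\{s,w\}$ for the ring of convergent power series in $s$
and $w$. Graded objects are completed degree by degree, and $u$ is a variable of
degree $2$.

Throughout, $(X,\omega)$ is a closed connected symplectic manifold of dimension
$2n>0$ with $c_1(X)=0$. The class of $\omega$, which we also write $\omega$, is
integral. We fix a homogeneous basis $(e_a)$ of $H:=H^\bullet(X;\C)$ with
$e_0=1$.

On the other side, $Y$ is a smooth, projective, geometrically connected variety
of dimension $n$ over $\K_B$ whose canonical bundle is trivial. Its equations are
not assumed to converge.

\subsection{The convergence problem}

For $\beta\in H_2(X;\Z)/\text{torsion}$ and $k\ge3$, let
$\langle a_1,\dots,a_k\rangle_\beta$ be the primary genus-zero Gromov--Witten
invariant. We call the series
\[
\langle a_1,\dots,a_k\rangle:=\sum_\beta\langle a_1,\dots,a_k\rangle_\beta\,
Q^{\omega(\beta)}\in\C\power{Q}
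\]
the \emph{correlators} of $X$. They are expected to converge. A stronger
expectation, which allows no cancellation between classes of the same area, is
that there is a constant $C$ with
\begin{equation}\label{eq:bound}
\left|\langle e_{a_1},\dots,e_{a_k}\rangle_\beta\right|\le k!\,C^{\,k+\omega(\beta)}
\qquad\text{for all $k$, $a_i$ and $\beta$ with $\omega(\beta)\ge0$.}
\end{equation}
This bound makes the full genus-zero potential converge absolutely near the
large-volume limit. Big quantum cohomology is then an analytic Frobenius
(super)manifold.

Convergence is known where the invariants can be computed or reconstructed.
Examples are the ambient invariants of many complete intersections
\cite{Giv,Iri07,Zin}, flag varieties \cite{LLYZ}, and manifolds with suitable
torus actions \cite{Mil,Iri26}. For a general smooth projective variety, McLean
\cite{McL} has proved a bound of factorial type in the degree, which does not
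give convergence. We will deduce convergence from properties of the Fukaya
category, without computing any invariant.

\subsection{Homological mirror symmetry}

Let $\cF(X)$ be a $\Z$-graded, $\K_A$-linear version of the Fukaya category with
the properties listed in \S\ref{subsec:props}. By \cite{GS}, the relative Fukaya
category is such a version. As in \cite{GPS}, $X$ and $Y$ are
\emph{homologically mirror} if there are an isomorphism
$\psi\colon\Spec\K_A\to\Spec\K_B$ of formal punctured discs and a Morita
equivalence between $\cF(X)$ and $\psi^*D^b_{\mathsf{dg}}Coh(Y)$.

Each side carries a polarized variation of semi-infinite Hodge structures
(\vhs). The $A$-model $\cH^A(X)$ is $H\otimes\K_A[u]$, with the connection
$\nabla_\theta=\theta-u^{-1}\omega\star$. The $B$-model $\cH^B(Y)$ is the Rees
module of $H^\bullet_{\mathsf{dR}}(Y)$, with the Gauss--Manin connection. Both
are polarized by integration. The following theorem confirms a prediction of
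Kontsevich \cite{Kon}.

\begin{thm}[{\cite[Theorem A]{GPS}, \cite{GS}, \cite{Tu}}]\label{thm:formal}
If $X$ and $Y$ are homologically mirror, there is an isomorphism of polarized
\vhs{} over $\K_A$,
\begin{equation}\label{eq:formal}
\cH^A(X)\cong\psi^*\cH^B(Y).
\end{equation}
\end{thm}

In \cite{GPS} this rested on symplectic foundations and on a $B$-side
conjecture. These have been supplied by Ganatra--Sheridan \cite{GS} and Tu
\cite{Tu} respectively. The hypothesis of maximal unipotence made in \cite{GPS}
can be omitted, by automatic generation \cite{Gan,San}. Ganatra and Sheridan
also recover the formal Frobenius manifold of big quantum cohomology from
$\cF(X)$. All these results concern formal series. Our main theorem makes them
analytic.

\begin{main}\label{thm:A}
Suppose that $X$ and $Y$ are homologically mirror.
\begin{enumerate}
\item There is a smooth projective variety $Y^{\an}$ over $\K_A^{\an}$ with
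$Y^{\an}\otimes\K_A\cong\psi^*Y$.
\item All correlators of $X$ converge on a common disc. For any $Y^{\an}$ as in
(1), the isomorphism \eqref{eq:formal} is defined over $\K_A^{\an}$. It is
therefore the Laurent expansion of an isomorphism of holomorphic polarized
\vhs{} over a punctured disc $0<|Q|<\delta$.
\item If $(X,\omega)$ is K\"ahler, or if $H^2(Y,\cO_Y)=0$, then the bound
\eqref{eq:bound} holds.
\end{enumerate}
\end{main}

\begin{rmk}
By (1) and (2), the quantum connection is the Gauss--Manin connection of a family
of complex projective manifolds. Up to shifts of the filtration, it thus
underlies a sum of polarizable integral variations of Hodge structure. Part (3)
controls every curve class and every insertion, although the hypothesis involves
only one symplectic class and no bulk deformation.
\end{rmk}

\subsection{Convergence without a mirror}

Much of Theorem~\ref{thm:A} uses only that $\cF(X)$ is homologically smooth.

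\begin{main}\label{thm:B}
Suppose that $\cF(X)$ is non-zero and homologically smooth.
\begin{enumerate}
\item For some $m$, the category $\cF(X)\otimes\K$ is Morita equivalent to a
finite-dimensional $A_\infty$ algebra all of whose structure constants lie in
one finitely generated $\C$-subalgebra of $\K^{\an}$.
\item All correlators of $X$ converge on a common disc.
\item The field generated over $\C$ by all the correlators is finitely generated
and closed under $\theta$. In particular, each correlator $g$ satisfies a
non-trivial polynomial equation $P(g,\theta g,\dots,\theta^jg)=0$ with complex
coefficients.
\end{enumerate}
\end{main}

Here $X$ need not be K\"ahler or satisfy Hard Lefschetz.

\begin{rmk}
Seidel \cite{Sei21} has found explicit finitely generated fields of definition
for Fukaya categories of certain Calabi--Yau hypersurfaces, using Lefschetz
pencils. Part (1) is less explicit, but needs no pencil. Differential fields like
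that of (3) are familiar from the $B$-model, see for instance \cite{AMSY}. For
monotone manifolds, Pomerleano and Seidel \cite{PoS} use finiteness properties
of Fukaya categories to control the singularities of the quantum connection.
\end{rmk}

\begin{rmk}
We do not prove \eqref{eq:bound} from smoothness alone, except under the
criterion of Proposition~\ref{prop:bound}. Nor do we treat higher genus, or
compare the integral structure coming from $Y^{\an}$ with the one defined by the
Gamma class.
\end{rmk}

\subsection{Algebraic models}

We will regard $\cF(X)$ as a formal arc in an algebraic family of categories.

\begin{defn}\label{defn:model}
A \emph{model} $(R,\cA,\gamma)$ of $\cF(X)$ consists of:
\begin{itemize}
\item a domain $R=\C[x_1,\dots,x_d,z_1,\dots,z_r]/(f_1,\dots,f_r)$ in which
$\det(\partial f/\partial z)$ is a unit, so that the $x_i$ are \'etale
coordinates on $\Spec R$;
\item a minimal, unital, homologically smooth $A_\infty$ algebra $(\cA,\mu)$ over
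$R$, such that $\cA$, $\HH^\bullet(\cA)$ and $\HH_\bullet(\cA)$ are free
$R$-modules of finite rank;
\item a $\C$-algebra homomorphism $\gamma\colon R\to\K$ for some $m$, and a Morita
equivalence between $\cA_\K:=\cA\otimes_\gamma\K$ and $\cF(X)\otimes\K$.
\end{itemize}
The model is \emph{effective} if the Kodaira--Spencer classes
$[\gamma(\partial_{x_i}\mu)]\in\HH^2(\cA_\K)$ are linearly independent. Here
$\partial_{x_i}$ acts on the structure constants in a basis of $\cA$.
\end{defn}

\begin{main}\label{thm:C}
If $\cF(X)$ is non-zero and homologically smooth, then it has an effective model,
and every effective model satisfies $\gamma(R)\subset\K^{\an}$.
\end{main}

The idea is as follows. The identity $\omega\star1=\omega$ says that $\gamma$ is a
straight line in canonical coordinates. This is a system of analytic equations
on the arc. For an effective model the Jacobian of the system has full rank, and
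a formal solution of such a system converges.

\begin{rmk}
Canonical coordinates go back to Morrison and Deligne \cite{Mor,Del97}, and
\cite{GPS} use them to determine $\psi$. The closest precedent for using them to
prove convergence is the work of Ruddat and Siebert \cite{RS}, who deduce the
analyticity of Gross--Siebert families from an explicit computation of periods.
In our argument the periods are constrained by the open--closed map. The passage
from small to big quantum cohomology uses Barannikov's normal form \cite{Bar},
together with versality of the bulk deformation as in \cite[\S1.5]{GS}.
\end{rmk}

\subsection{Proof of Theorem \ref{thm:A}}

Since $Y$ is smooth, so is $\cF(X)$, and Theorems~\ref{thm:B} and~\ref{thm:C}
apply. Proposition~\ref{prop:geom} shows that a chart of the moduli stack of
polarized varieties at $\psi^*Y$ gives an effective model. By
Theorem~\ref{thm:C}, the moduli point converges as a series in $Q^{1/m}$.
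Lemma~\ref{lem:descent} removes the root and gives (1).

The first statement of (2) is Theorem~\ref{thm:B}(2). The isomorphism
\eqref{eq:formal} is homogeneous, so it is determined by its value at $u=1$.
There it intertwines the Gauss--Manin connection of $Y^{\an}$, which is defined
over $\K_A^{\an}$, with $\theta-\omega\star$, whose matrix converges and has no
pole. By Lemma~\ref{lem:regsing}, it converges.

Part (3) follows from Propositions~\ref{prop:bound} and~\ref{prop:span}. \qed

\subsection{Application: Batyrev mirror pairs}

Let $X$ be a crepantly resolved toric Calabi--Yau hypersurface satisfying the
hypotheses of \cite[Theorem B]{GHHPS}. These require that $\dim_\C X\ge3$, that
the fan on the mirror side be smooth, and that the `MPCS' and `connectedness'
conditions of that paper hold. Take the coefficient field to be $\C$ and the
K\"ahler class to be integral. That theorem, with the foundations of \cite{GS},
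says that $X$ is homologically mirror to a smooth anticanonical hypersurface in a
smooth projective toric variety over $\K_A$. So the following is unconditional.

\begin{cor}
The bound \eqref{eq:bound} holds for every such $X$.
\end{cor}

The insertions here need not be restricted from the ambient toric variety, as
they must be in the quantum Lefschetz method of \cite{Giv,Iri07}.

\section{Convergent series}\label{sec:series}

The results of this section are elementary. The first is a standard form of the
implicit function theorem, of the kind used in Artin approximation \cite{Art}.

\subsection{Formal solutions of analytic equations}

\begin{lem}\label{lem:ift}
Let $w=(w_1,\dots,w_d)$, $z=(z_1,\dots,z_r)$ and $f\in\C\{s,w,z\}[s^{-1}]^r$. Let
$w(s)$ and $z(s)$ be tuples in $s\C\power{s}$ at which $f=0$ and
$\det\partial_zf\ne0$. For $M$ large, write $w(s)=p(s)+s^Mw'(s)$, where $p$ is a
polynomial of degree at most $M$ and $w'(0)=0$. Then there is
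$\tilde z\in s\C\{s,w'\}^r$ with
\[
f(s,\,p+s^Mw',\,\tilde z)=0\qquad\text{and}\qquad\tilde z(s,w'(s))=z(s).
\]
In particular, if $d=0$ then $z(s)$ converges.
\end{lem}

\begin{proof}
Multiply $f$ by a power of $s$ to remove its pole. Let $a$ be the order of
$\det\partial_zf$ along the given solution, and take $M\ge2a+2$. Let $z_M$ be the
truncation of $z(s)$ to degree $M$. Then $f(s,p,z_M)=O(s^{M+1})$, and the
determinant of $D:=\partial_zf(s,p,z_M)$ has order $a$. By Taylor's formula,
\[
f(s,\,p+s^Mw',\,z_M+s^{a+1}\zeta)=s^{a+1}D\zeta+s^{2a+2}g(s,w',\zeta)
\]
with $g$ convergent. This vanishes exactly when $\zeta+s\,(s^aD^{-1})g=0$, and
$s^aD^{-1}$ is holomorphic. The usual implicit function theorem gives a
convergent solution $\zeta(s,w')$ vanishing at the origin. Uniqueness of formal
solutions gives $\zeta(s,w'(s))=s^{-a-1}(z(s)-z_M)$. Put
$\tilde z:=z_M+s^{a+1}\zeta$.
\end{proof}

If $f$ is polynomial in $w$ and $z$, we may first translate these variables by
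Laurent polynomials. The lemma then applies to any solution over $\K$ at which
$\det\partial_zf\neq0$, with poles in $s$ allowed in $p$ and $\tilde z$.

\begin{lem}\label{lem:regsing}
Let $B_1,B_2$ be square matrices over $\K^{\an}$, and suppose that $B_2$ has no
pole. If an invertible matrix $h$ over $\K$ satisfies
$h\circ(\theta+B_1)=(\theta+B_2)\circ h$, then $h$ converges.
\end{lem}

\begin{proof}
The $\C\power{s}$-lattice spanned by the columns of $h^{-1}$ is preserved by
$\theta+B_1$. Sufficiently long truncations of these columns span the same
lattice. After a change of basis with Laurent polynomial entries, we may
therefore assume that $B_1$ and $h$ have no pole. Then $\theta h=hB_1-B_2h$ is a
linear system with a singularity of the first kind. Formal solutions of such a
system converge \cite[Chapter 4, Theorem 3.1]{CL}.
\end{proof}

\subsection{Moderate series}

\begin{defn}
A series $g\in\K\power{y}$ in finitely many variables $y$ is \emph{moderate} if
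$s^Mg(s,s^My)\in\C\{s,y\}$ for some, and hence all, large $M$. Moderate series
form a ring $\K\{y\}$, which contains $\K^{\an}[y]$ and is closed under
differentiation.
\end{defn}

\begin{lem}\label{lem:mod}
\begin{enumerate}
\item A moderate series which is a unit in $\K\power{y}$ is a unit in $\K\{y\}$.
Substituting moderate series that vanish at $y=0$ into a moderate series gives a
moderate series.
\item Let $f\in\K\{y,z\}^r$, with $z=(z_1,\dots,z_r)$, satisfy $f(0,0)=0$ and
$\det\partial_zf(0,0)\ne0$. Then the formal solution $z(y)$ of $f=0$ with $z(0)=0$
is moderate. In particular, the inverse of a moderate change of coordinates is
moderate.
\item If $\partial_{y_i}\Pi=\Theta_i\Pi$ for all $i$, where the matrices
$\Theta_i$ are moderate and $\Pi(0)=\id$, then $\Pi$ is moderate. A series which
vanishes at $y=0$ and has moderate partial derivatives is moderate.
\item $\K\{y\}\cap\C\power{s,y}=\C\{s,y\}$.
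\end{enumerate}
\end{lem}

\begin{proof}
Suppose $g$ is moderate and vanishes at $y=0$. Given $N$, we have
$g(s,s^My)\in s^N\C\{s,y\}$ for all large $M$. This gives (1). For (2), rescale
$y$ and $z$ by a power of $s$, and apply Lemma~\ref{lem:ift} to the zero solution.
For (3), rescale $y$ so that the coefficients of the equations become holomorphic,
and solve with $s$ as a parameter. For (4), the coefficient of $s^jy^\alpha$ in
$g$ is the coefficient of $s^{j+M+M|\alpha|}y^\alpha$ in a convergent series. It
is thus bounded exponentially in $j+|\alpha|$.
\end{proof}

\begin{lem}\label{lem:LU}
Let $\Lambda\subset\Lambda'$ be either $\K^{\an}\subset\K$ or
$\K\{y\}\subset\K\power{y}$. Let $T_+$ and $T_-$ be automorphisms of
$H\otimes\Lambda'$ such that $T_+-\id$ strictly raises degree and $T_-$ does not
raise degree. If $T_+T_-$ has entries in $\Lambda$, then so do $T_+$ and $T_-$.
\end{lem}

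\begin{proof}
For each $j$, the minor of $T_+T_-$ indexed by $H^{\le j}$ equals that of $T_-$.
It is a unit in $\Lambda'$, hence in $\Lambda$. Block Gaussian elimination
therefore gives a factorization of the same type over $\Lambda$. Such
factorizations are unique.
\end{proof}

\section{\vhs{} from deformations}\label{sec:def}

This section collects the deformation theory we need, in a form that keeps track
of rings of definition.

\subsection{Conventions}

Let $(\cC,\mu)$ be a cohomologically unital $\Z$-graded $A_\infty$ category over a
commutative $\C$-algebra $R$. We assume that its morphism modules are free, with
chosen homogeneous bases. Let $\tau$ be a finite set of graded-commuting
variables. A \emph{deformation} of $\cC$ over $R\power{\tau}$ is an element
$\nu\in\CC^\bullet(\cC)\power{\tau}$ of degree $2$, vanishing at $\tau=0$, such
that $\mu+\nu$ satisfies the $A_\infty$ relations. Curvature is allowed. So
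deformations are Maurer--Cartan elements for the $\mathsf{dg}$ Lie algebra
$\CC^\bullet(\cC)[1]$.

Let $\HC^-(\cC,\nu)$ be the cohomology of
$(\CC_\bullet(\cC)\power{\tau,u},\,b_{\mu+\nu}+uB)$, formed from the non-unital
Hochschild complex. For a continuous derivation $v$ of $R\power{\tau}$, Getzler's
operator
\[
u\nabla_v=uv-b^{1|1}\bigl(v(\mu+\nu)\bigr)-uB^{1|1}\bigl(v(\mu+\nu)\bigr)
\]
commutes with the differential \cite{Get,She,GS}. Here $v$ acts on coefficients in
the chosen bases. The last two terms are universal expressions in $\mu+\nu$ and
$v(\mu+\nu)$, linear in the latter. Hence, at chain level, $u\nabla$ commutes with
the inclusion of a full subcategory, and it commutes with base change by the
chain rule. When $R=\K$, we use only combinations of $\theta$ and the
$\partial_{\tau_j}$.

\subsection{Base change}

Call $\nu$ \emph{free} if the reduction map $\HC^-(\cC,\nu)\to\HH_\bullet(\cC)$ is
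onto. Let $f\colon R\power{\tau}\to\K\power{z}$ be a continuous graded
homomorphism with $f(\tau)\subset(z)$. Applying $f$ to the structure constants of
$\mu+\nu$ gives a deformation of $\cC_\K:=\cC\otimes_R\K$, which we denote
$f_*\nu$.

\begin{lem}\label{lem:basechange}
Suppose that $R$ is a field or a smooth finitely generated $\C$-algebra, and that
$\HH_\bullet(\cC)$ is free of finite rank.
\begin{enumerate}
\item If $\nu$ is free, then $\HC^-(\cC,\nu)$ is a free $R\power{\tau,u}$-module
with reduction $\HH_\bullet(\cC)$. Moreover $f_*\nu$ is free, and
$\HC^-(\cC_\K,f_*\nu)$ is the pullback of $\HC^-(\cC,\nu)$ as a module with
connection.
\item If $f$ is injective and $f_*\nu$ is free, then $\nu$ is free.
\end{enumerate}
\end{lem}

\begin{proof}
The complex $\CC_\bullet(\cC)$ has free terms and free cohomology, and $R$ has
finite global dimension. So it retracts by deformation onto its cohomology. The
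homological perturbation lemma then retracts the deformed cyclic complex onto a
complex $(\HH_\bullet(\cC)\power{\tau,u},\delta)$, with $\delta\equiv0$ modulo
$(\tau,u)$. By Nakayama's lemma, $\nu$ is free exactly when the cycles of this
complex generate it, that is, when $\delta=0$.

Now apply $f$ to all the maps in the retraction, and complete. This retracts the
cyclic complex of $f_*\nu$ onto $(\HH_\bullet(\cC_\K)\power{z,u},f(\delta))$. So
$f_*\nu$ is free exactly when $f(\delta)=0$. Both claims follow.
\end{proof}

\subsection{Morita invariance}

A deformation $\nu$ over $\K\power{t}$ is \emph{miniversal} if its first-order
classes $[\partial_{t_a}\nu|_{t=0}]$ form a basis of $\HH^\bullet(\cC)$.

\begin{lem}\label{lem:versal}
Let $\nu$ be miniversal, and let $I\subset(z)$ be a homogeneous ideal. Every
deformation of $\cC$ over $\K\power{z}/I$ is gauge equivalent to $f_*\nu$ for some
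$\K$-linear $f$. In particular, it lifts to $\K\power{z}$.
\end{lem}

\begin{proof}
Suppose the given deformation agrees with $f_*\nu$ modulo $(z)^j$. Modulo
$(z)^{j+1}$, the difference is a cocycle. We can make it exact by changing $f$ in
order $j$, and then remove it by a gauge transformation of order $j$. This proves
the first claim by induction. For the second, lift $f$ and the gauge
transformation.
\end{proof}

\begin{prop}\label{prop:morita}
Let $\cC_1$ and $\cC_2$ be Morita equivalent over $\K$, and let $\nu_1$ be a
miniversal deformation of $\cC_1$ over $\K\power{t}$. Then $\cC_2$ has a
miniversal deformation. For any deformation $\nu_2$ of $\cC_2$ over
$\K\power{z}$, there are a $\K$-linear $f\colon\K\power{t}\to\K\power{z}$ and an
isomorphism of modules with connection
\[
\HC^-(\cC_2,\nu_2)\cong\HC^-(\cC_1,f_*\nu_1)
\]
lifting the Morita isomorphism on $\HH_\bullet$. The first-order classes of
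$\nu_2$ and $f_*\nu_1$ correspond under the Morita isomorphism on $\HH^\bullet$.
\end{prop}

\begin{proof}
We first construct a category $\cC$ which contains $\cC_1$ and $\cC_2$ as disjoint
full subcategories, each of which split-generates. The Morita equivalence embeds
both, up to quasi-isomorphism, in one category of modules. Let $\cD$ be a minimal
model for the resulting category on the set
$\mathrm{Ob}\,\cC_1\sqcup\mathrm{Ob}\,\cC_2$. Over a field, every $A_\infty$
category is related by a formal diffeomorphism to the direct sum of its minimal
model and an acyclic part with only a differential \cite[Chapter 1]{Sei08}. Thus
$\cC_i\cong\cD|_{\mathrm{Ob}\,\cC_i}\oplus N_i$, with $N_i$ such an acyclic part.
Extend these two formal diffeomorphisms by the identity on strings of objects
that meet both $\cC_1$ and $\cC_2$. Transporting the structure of
$\cD\oplus N_1\oplus N_2$ along the result gives $\cC$. Extend the chosen bases
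to $\cC$.

The restriction maps $\rho_i\colon\CC^\bullet(\cC)\to\CC^\bullet(\cC_i)$ are
surjective maps of $\mathsf{dg}$ Lie algebras. They are quasi-isomorphisms, by
Morita invariance of Hochschild cohomology. So each $\nu_i$ lifts to a
deformation $\tilde\nu_i$ of $\cC$. Both $\tilde\nu_1$ and $\rho_2\tilde\nu_1$ are
miniversal. By Lemma~\ref{lem:versal},
$\tilde\nu_2=\exp(\xi)\cdot f_*\tilde\nu_1$ for some $f$ and $\xi$. Let $\xi'$ be
the extension of $\rho_2\xi$ by zero. Then $\nu:=\exp(\xi')\cdot f_*\tilde\nu_1$
restricts to $f_*\nu_1$ on $\cC_1$ and to $\nu_2$ on $\cC_2$.

The two inclusions now induce maps
\[
\HC^-(\cC_2,\nu_2)\longrightarrow\HC^-(\cC,\nu)\longleftarrow\HC^-(\cC_1,f_*\nu_1)
\]
which respect connections. The underlying chain maps are quasi-isomorphisms
modulo $(z,u)$, by Morita invariance of Hochschild homology. By completeness they
are quasi-isomorphisms.
\end{proof}

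\subsection{Smooth and proper algebras}\label{subsec:toen}

We use the following results on $\mathsf{dg}$ algebras over commutative rings. We
pass freely between such algebras and their $A_\infty$ models.
\begin{itemize}
\item A smooth and proper algebra over a filtered colimit of rings is obtained by
base change from a smooth and proper algebra over one of the rings \cite{Toe}.
Perfect modules descend in the same way \cite[\S2]{TV}.
\item A module over a smooth and proper algebra is perfect if and only if it is
perfect over the ground ring \cite[\S2]{TV}.
\end{itemize}
For a smooth and proper algebra, the Hochschild chain and cochain complexes are
perfect and commute with derived base change. A perfect bimodule between two such
algebras is invertible over an open subset of the spectrum of the ground ring.
Indeed, the cones of the unit and counit of the associated adjunction are perfect
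complexes which commute with base change. Finally, a smooth and proper category
over a field is Morita equivalent to a smooth and proper algebra, since the
finitely many objects needed to build the diagonal bimodule split-generate.

\section{The Fukaya category}\label{sec:fuk}

\subsection{Gromov--Witten invariants}\label{subsec:gw}

We use the standard properties of genus-zero invariants \cite{McS}. They are
graded symmetric and satisfy the unit and divisor axioms. Since $c_1(X)=0$, the
invariant $\langle a_1,\dots,a_k\rangle_\beta$ vanishes unless
\begin{equation}\label{eq:dim}
\sum_i(|a_i|-2)=2n-6.
\end{equation}
Let $\sB$ be the set of classes $\beta\neq0$ for which some invariant is non-zero,
and put
\[
\sN:=\{b\in H^2: b\cdot\beta=0\text{ for all }\beta\in\sB\}.
\]
For every compatible almost complex structure, each $\beta\in\sB$ is represented
by a holomorphic stable map. Integrating closed $2$-forms over it gives
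\begin{equation}\label{eq:norm}
\omega(\beta)\ge1\qquad\text{and}\qquad\|\beta\|\le C_0\,\omega(\beta)
\end{equation}
for a constant $C_0$. For a formal variable $b\in H^2$, set
\[
\langle a_1,\dots,a_k\rangle(b):=\sum_\beta\langle a_1,\dots,a_k\rangle_\beta\,
Q^{\omega(\beta)}e^{b\cdot\beta}.
\]
This depends only on $b$ modulo $\sN$. Let $\star_t$ be the big quantum product,
where $t=\sum t_ae_a$ and $|t_a|=2-|e_a|$. By the divisor axiom, the series above
are the derivatives at $t=b$ of the functions $\int_X(a_1\star_ta_2)\cup a_3$.

The next lemma is the usual description of Givental's fundamental solution
\cite{Giv}.

\begin{lem}\label{lem:J}
There is $J\in\End(H)\power{Q}$ such that $J-\id$ raises degree by at least $2$,
the $H^2$-component of $J(1)$ vanishes, and
$J\circ(\theta-\omega\star)=(\theta-\omega\cup)\circ J$.
\end{lem}

\begin{proof}
We seek $J=\sum J_j$, where $J_j$ raises degree by $2j$ and $J_0=\id$. The
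equation reads $\theta J_{j+1}=(\omega\cup)J_j-J_j(\omega\star)$. By induction the
right side vanishes at $Q=0$, so there is a unique solution $J_{j+1}$ vanishing at
$Q=0$. Finally $\theta J_1(1)=\omega-\omega\star1=0$.
\end{proof}

\subsection{Required properties}\label{subsec:props}

We require $\cF(X)$ to be a proper, cohomologically unital, $\Z$-graded $A_\infty$
category over $\K_A$ with the following properties. The references are to their
proofs for the relative Fukaya category.

\begin{enumerate}
\item[(F1)] There is a deformation $\nu^{\mathrm{big}}$ of $\cF(X)$ over
$\K_A\power{t}$, whose first-order classes are given by the closed--open map
$\cC\cO\colon H\otimes\K_A\to\HH^\bullet(\cF(X))$
\cite[Definition--Lemma 1.4, Theorem 1.6]{GS}.
\item[(F2)] There is a $\K_A\power{t,u}$-linear cyclic open--closed map
\[
\cO\cC^-\colon\HC^-(\cF(X),\nu^{\mathrm{big}})[-n]\to H\otimes\K_A\power{t,u}.
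\]
It intertwines $u\nabla_v$ with
\begin{equation}\label{eq:DG}
uv-\Bigl(\frac{v(Q)}{Q}\,\omega+v(t)\Bigr)\star_t
\end{equation}
\cite[Theorems 1.13 and 1.16]{GS}. It lifts the open--closed map
$\cO\cC\colon\HH_\bullet(\cF(X))[-n]\to H\otimes\K_A$.
\item[(F3)] If $\cF(X)$ is non-zero and homologically smooth, then $\cC\cO$,
$\cO\cC$ and $\cO\cC^-$ are isomorphisms \cite[Theorem 1.12, Lemma 1.14]{GS}.
\item[(F4)] The map $\cO\cC^-$ respects polarizations \cite[Theorem 1.15]{GS}.
\end{enumerate}

Property (F4) enters only through Theorem~\ref{thm:formal}. In the situation of
(F3), the deformation $\nu^{\mathrm{big}}$ is miniversal and free. From now on we
suppress the shift $[-n]$.

\section{Proofs}\label{sec:proofs}

In this section $\cF(X)$ is non-zero and homologically smooth.
Propositions~\ref{prop:exist} and~\ref{prop:arc} together prove
Theorem~\ref{thm:C}.

\subsection{Effective models}

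\begin{prop}\label{prop:exist}
The category $\cF(X)$ has an effective model.
\end{prop}

\begin{proof}
Let $\overline\K=\bigcup_m\C\laur{Q^{1/m}}$ be the algebraic closure of $\K_A$. By
\S\ref{subsec:toen}, there are a finitely generated extension
$k\subset\overline\K$ of $\C$ and a smooth and proper algebra $A$ over $k$ such
that $A\otimes\overline\K$ is Morita equivalent to $\cF(X)\otimes\overline\K$.
Choose them so that the transcendence degree $d$ of $k$ is as small as possible.

Descend $A$ to a smooth and proper algebra over a finitely generated domain $R$
with fraction field $k$. After localizing, $R$ has the form required in
Definition~\ref{defn:model}, and the cohomology and Hochschild (co)homology of the
algebra are free. Let $\cA$ be a strictly unital minimal model, with a basis
containing the unit. We may take $A=\cA\otimes_Rk$. The inclusion $\gamma$ of $R$
and the Morita equivalence are both defined over some $\K$, so we have a model.
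It is effective provided that no non-zero $v\in\mathrm{Der}_\C(k)$ has
$[v\mu]=0$ in $\HH^2(A)$.

Suppose that $v\ne0$ and $v\mu=[\mu,\xi]$, where $\xi$ is a normalized cochain.
Consider the ring homomorphism
$\phi:=\exp(\epsilon v)\colon k\to k\power{\epsilon}$. We have
\[
\partial_\epsilon\phi(\mu)=\phi(v\mu)=[\phi(\mu),\phi(\xi)].
\]
Integrating this equation gives a gauge equivalence between $\phi(\mu)$ and
$\mu$. This is a strictly unital, possibly curved, $A_\infty$ isomorphism from
$\cA\otimes_\phi k\power{\epsilon}$ to $A\power{\epsilon}$ which is the identity
modulo $\epsilon$. Pull back the diagonal bimodule along it on one side. The sums
involved converge $\epsilon$-adically. We obtain a bimodule over these two
uncurved algebras which is free of finite rank over $k\power{\epsilon}$ and
reduces to the diagonal bimodule of $A$.

By \S\ref{subsec:toen}, this bimodule is perfect, and descends to a finitely
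generated $k$-subalgebra $R'\subset k\power{\epsilon}$ containing $\phi(R)$. It is
invertible over an open set $W\subset\Spec R'$. The set $W$ contains the point
$\epsilon=0$, and is therefore dense.

Choose $x\in R$ with $v(x)\ne0$. Then $\phi(x)$ is a non-constant power series, so
it is transcendental over $k$. The map $\phi(x)\colon W\to\mathbb A^1_k$ is
therefore dominant, and its image omits only finitely many points. Hence there are
$c\in\C$ and a $k$-linear point $\pi\colon R'\to\overline\K$ of $W$ with
$\pi\phi(x)=c$. The algebra $\cA\otimes_{\pi\phi}\overline\K$ is Morita equivalent
to $A\otimes\overline\K$, and it is defined over the fraction field of
$\pi\phi(R)$. That field has transcendence degree less than $d$, because $\pi\phi$
kills $x-c\ne0$. This contradicts the choice of $k$.
\end{proof}

\subsection{Comparison with the $A$-model}\label{subsec:compare}

Fix a model $(R,\cA,\gamma)$. Since the $x_i$ are \'etale coordinates, $\gamma$ has
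a unique lift
\[
\hat\gamma\colon R\to\K\power{y},\qquad\hat\gamma(x_i)=\gamma(x_i)+y_i,
\]
where $y_1,\dots,y_d$ have degree $0$. Its kernel is a proper ideal preserved by
all the $\partial_{x_i}$. So $\hat\gamma$ is injective.

\begin{prop}\label{prop:compare}
There are a finite free graded $R\power{\tau,u}$-module $E$ with a connection
$u\nabla$, a series $t=t(y,\tau)\in H\otimes\K\power{y,\tau}$ of degree $2$
vanishing at the origin, and a graded isomorphism
\[
\Phi\colon\hat\gamma^*E\to H\otimes\K\power{y,\tau,u}
\]
which carries $u\nabla_v$ to \eqref{eq:DG}. The matrix $\partial t/\partial\tau$
is invertible at the origin. The vectors
\[
\kappa_i:=\partial_{y_i}t(0,0)\in H^2\otimes\K
\]
are linearly independent if and only if the model is effective.
\end{prop}

\begin{proof}
We claim that $\cA$ has a deformation $\nu$ over some $R\power{\tau}$ whose
first-order classes are a basis of $\HH^\bullet(\cA)$. It exists modulo
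$(\tau)^2$. The obstruction to extending it from $R\power{\tau}/(\tau)^j$ to the
next order lies in $\HH^\bullet(\cA)\otimes_R(\tau)^j/(\tau)^{j+1}$. Applying
$\hat\gamma$ gives a deformation of $\cA_\K$ over $\K\power{y,\tau}/(\tau)^j$. This
extends, by Proposition~\ref{prop:morita} and Lemma~\ref{lem:versal}. So the
obstruction is killed by the map
\[
\HH^\bullet(\cA)\to\HH^\bullet(\cA\otimes_{\hat\gamma}\K\power{y})
=\HH^\bullet(\cA)\otimes_{\hat\gamma}\K\power{y}.
\]
This map is injective, which proves the claim.

Put $E:=\HC^-(\cA,\nu)$. Apply Proposition~\ref{prop:morita} with
$\nu_1=\nu^{\mathrm{big}}$ and $\nu_2=\hat\gamma_*\nu$, and let $t(y,\tau)$ be the
image of $t$ under $f$. By Lemma~\ref{lem:basechange}(1), $f_*\nu^{\mathrm{big}}$
is free, and hence so is $\hat\gamma_*\nu$. By Lemma~\ref{lem:basechange}(2),
$\nu$ is free. Define $\Phi$ to be the composite
\[
\hat\gamma^*E\cong\HC^-(\cA_\K,\hat\gamma_*\nu)
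\cong\HC^-(\cF(X)_\K,f_*\nu^{\mathrm{big}})\cong H\otimes\K\power{y,\tau,u},
\]
whose last step is the pullback of $\cO\cC^-$. The remaining assertions follow by
comparing first-order classes. Indeed, $\cC\cO(\kappa_i)$ corresponds to
$[\gamma(\partial_{x_i}\mu)]$, and the classes $\cC\cO(\partial_{\tau_j}t(0,0))$
correspond to a basis of $\HH^\bullet(\cA_\K)$.
\end{proof}

Choose a homogeneous basis $(\varepsilon_a)$ of $E$ with $|\varepsilon_a|=|e_a|$,
and use it to regard $\Phi$ as a matrix. Setting $\tau=0$ and then $u=1$ turns $E$
into a free $R$-module $V$ with a connection
$\nabla_{x_i}=\partial_{x_i}+\Theta_i$. It turns $\Phi$ into a matrix $\Phi(y)$
over $\K\power{y}$. The connection on $V$ is flat, because \eqref{eq:DG} is flat
and $\hat\gamma$ is injective.

For reasons of degree, $t(y,0)$ lies in $H^2\otimes\K\power{y}$. Since $\Phi$ is
homogeneous and involves no negative powers of $u$, the matrix $\Phi(y)$ does not
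raise degree. In particular $\Phi(y)\varepsilon_0=\lambda(y)\cdot1$ for a unit
$\lambda(y)$. Write $\Phi_0:=\Phi(0)$ and $\lambda:=\lambda(0)$. Evaluating
\eqref{eq:DG} at the origin, we find that $\Phi_0$ carries the connection on
$\gamma^*V$ to $\theta-\omega\star$, and that
\begin{equation}\label{eq:KS}
\Phi_0(\nabla_{x_i}\varepsilon_0)=\partial_{y_i}\lambda(0)\cdot1-\lambda\kappa_i.
\end{equation}

\subsection{Convergence of the arc}

\begin{prop}\label{prop:arc}
If the model is effective, then $\gamma(R)\subset\K^{\an}$ and $\Phi_0$ has entries
in $\K^{\an}$.
\end{prop}

\begin{proof}
\emph{Step 1: an analytic neighbourhood of the arc.}
Apply Lemma~\ref{lem:ift} to the equations defining $R$. We obtain a homomorphism
\[
\Gamma\colon R\to\C\{s,w\}[s^{-1}],\qquad\Gamma(x_i)=p_i(s)+s^Mw_i,
\]
with $p_i$ a Laurent polynomial. We also obtain a tuple $w(s)$ in $s\C\power{s}$
such that $\Gamma|_{w=w(s)}=\gamma$. We must show that $w(s)$ converges.

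On $\Gamma^*V$, the matrix of $\nabla_{w_i}$ is $s^M\Gamma(\Theta_i)$. Consider a
further substitution $w=w_{N}(s)+s^{N}w'$, where $w_{N}$ is the truncation of
$w(s)$ to degree $N$. This replaces $M$ by $M+N$, and does not increase the pole
order of $\Gamma(\Theta_i)$. We may therefore assume that every
$s^M\Gamma(\Theta_i)$ is holomorphic.

\emph{Step 2: a flat frame.}
By flatness, there is an invertible matrix $G$ over $\C\{s,w\}$ with
$\partial_{w_i}G=-s^M\Gamma(\Theta_i)G$ and $G|_{w=0}=\id$. In the frame given by
its columns, $\nabla_{w_i}=\partial_{w_i}$ and $\nabla_\theta=\theta+B$. By flatness
again, $B$ is independent of $w$. So it is a matrix over $\K^{\an}$.

It follows that the connection on $\gamma^*V$, in the frame $G(s,w(s))$, is
$\theta+B$. With $J$ as in Lemma~\ref{lem:J}, the matrix
\[
h:=J\,\Phi_0\,G(s,w(s))
\]
intertwines $\theta+B$ with $\theta-\omega\cup$. By Lemma~\ref{lem:regsing}, $h$
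converges.

\emph{Step 3: the equations.}
Consider the convergent vector
\[
\sigma(s,w):=h\,G(s,w)^{-1}\varepsilon_0\in H\otimes\C\{s,w\}[s^{-1}],
\]
and let $\sigma_2$ be its $H^2$-component. We have
$\partial_{w_i}\sigma=s^MhG^{-1}\Gamma(\Theta_i)\varepsilon_0$. Along $w=w(s)$, the
matrix $hG^{-1}$ equals $J\Phi_0$. So there $\sigma=\lambda J(1)$ and
$\partial_{w_i}\sigma=s^MJ\Phi_0(\nabla_{x_i}\varepsilon_0)$. By
Lemma~\ref{lem:J} and \eqref{eq:KS},
\[
\sigma_2(s,w(s))=0\qquad\text{and}\qquad
\partial_{w_i}\sigma_2(s,w(s))=-s^M\lambda\kappa_i.
\]
The $\kappa_i$ are linearly independent, so some $d$ components of $\sigma_2$ have
non-zero Jacobian determinant along $w(s)$. The last statement of
Lemma~\ref{lem:ift}, with $w$ as the unknown, shows that $w(s)$ converges.

Hence $\gamma(R)\subset\K^{\an}$. Moreover $J\Phi_0=hG(s,w(s))^{-1}$ converges, so
$\Phi_0$ converges by Lemma~\ref{lem:LU}.
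\end{proof}

\subsection{Convergence of the correlators}

\begin{prop}\label{prop:corr}
Suppose that the model is effective.
\begin{enumerate}
\item The series $t(y,0)$ is moderate, and so is every
$\langle a_1,\dots,a_k\rangle(t(y,0))$.
\item All correlators lie in one finitely generated $\C$-subalgebra of $\K^{\an}$.
\end{enumerate}
\end{prop}

\begin{proof}
We first work at $\tau=0$ and $u=1$. By Proposition~\ref{prop:arc} and
Lemma~\ref{lem:mod}(2), $\hat\gamma(R)\subset\K\{y\}$. Let $\Pi$ be the solution of
$\partial_{y_i}\Pi=-\hat\gamma(\Theta_i)\Pi$ with $\Pi(0)=\id$. It is moderate by
Lemma~\ref{lem:mod}(3). The matrix $T:=\Phi(y)\,\Pi\,\Phi_0^{-1}$ satisfies
\[
\partial_{y_i}T=(\partial_{y_i}t\,\star_t)\,T,\qquad T(0)=\id.
\]
As $t$ takes values in $H^2$, the operator $\partial_{y_i}t\,\star_t$ raises degree
by $2$. So $T-\id$ strictly raises degree. Lemma~\ref{lem:LU}, applied to
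$T^{-1}\Phi(y)=\Phi_0\Pi^{-1}$, shows that $T$ and $\Phi(y)$ are moderate. Hence
$\partial_{y_i}t=(\partial_{y_i}T)T^{-1}(1)$ is moderate, and so is $t(y,0)$.

Now restore $\tau$ and $u$, and put $\Lambda:=\K\{y\}$. Let
$\sE:=\sum\tau_j\partial_{\tau_j}$. Write $u\nabla_\sE=u\sE+\Theta$ on
$\hat\gamma^*E$, and put $S:=(\sE t)\star_t$. Both $\Theta$ and $S$ vanish at
$\tau=0$. The operator $\Theta$ has coefficients in $\Lambda$, while $S$ is
independent of $u$. Compatibility with the connections reads
$u\,\sE\Phi=\Phi\Theta+S\Phi$. Denoting the part of order $j$ in $\tau$ by a
superscript, we get
\begin{equation}\label{eq:rec}
uj\,\Phi^{(j)}-S^{(j)}\Phi^{(0)}
=\sum_{0\le i<j}\Phi^{(i)}\Theta^{(j-i)}+\sum_{0<i<j}S^{(j-i)}\Phi^{(i)}.
\end{equation}
By the first paragraph and homogeneity, $\Phi^{(0)}$ and its inverse have
coefficients in $\Lambda$. Multiply \eqref{eq:rec} on the right by this inverse.
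Setting $u=0$ determines $S^{(j)}$, and then the equation determines $\Phi^{(j)}$.
By induction, $S$ and $\Phi$ have coefficients in $\Lambda$.

Since $\sE t=S(1)$, the series $t':=t(y,\tau)-t(y,0)$ has coefficients in
$\Lambda$. Its Jacobian with respect to $\tau$ is invertible, so
$\Lambda\power{\tau}=\Lambda\power{t'}$. The operators
\[
(\partial_{\tau_j}t)\star_t=u\partial_{\tau_j}-\Phi\circ u\nabla_{\tau_j}\circ\Phi^{-1}
\]
have coefficients in $\Lambda$. Inverting the Jacobian, we find that each
$e_a\star_t$ is a matrix over $\Lambda\power{t'}$. Its derivatives at $t'=0$ give
the series $\langle a_1,\dots,a_k\rangle(t(y,0))$. This proves (1).

For (2), set $y=0$ and repeat the last two paragraphs. This time let
$\Lambda\subset\K^{\an}$ be the $\C$-algebra generated by $\gamma(R)$, the entries
of $\Phi_0^{\pm1}$, and the inverse of $\det(\partial t/\partial\tau)(0,0)$.
\end{proof}

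\begin{proof}[Proof of Theorem \ref{thm:B}]
Take an effective model. The structure constants of $\cA_\K$ lie in $\gamma(R)$,
which proves (1). The elements of a finitely generated subalgebra of $\K^{\an}$
converge on a common punctured disc, so Proposition~\ref{prop:corr}(2) gives (2).
It also shows that the field in (3) is a subextension of a finitely generated
extension of $\C$, and hence is finitely generated. This field is closed under
$\theta$, because
$\theta\langle a_1,\dots,a_k\rangle=\langle\omega,a_1,\dots,a_k\rangle$.
\end{proof}

\subsection{Exponential bounds}

\begin{prop}\label{prop:bound}
Suppose that, for some effective model, the $\kappa_i$ span $(H^2/\sN)\otimes\K$.
Then \eqref{eq:bound} holds.
\end{prop}

\begin{proof}
After setting some of the $y_i$ to zero, the map $y\mapsto t(y,0)\bmod\sN$ is a
moderate change of coordinates onto $H^2/\sN$. Fix insertions $a_1,\dots,a_k$. By
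Proposition~\ref{prop:corr}(1) and Lemma~\ref{lem:mod}(1),(2), the series
$\langle a_1,\dots,a_k\rangle(b)$ is moderate in $b$. It lies in $\C\power{Q,b}$,
so it converges by Lemma~\ref{lem:mod}(4). Thus there is $C_1$ such that, for all
$D\ge1$, the function
\[
p_D(b):=\sum_{\omega(\beta)=D}\langle a_1,\dots,a_k\rangle_\beta\,e^{b\cdot\beta}
\]
is bounded by $C_1^D$ on a fixed neighbourhood of $0\in H^2$.

Use integral coordinates $b_1,\dots,b_\rho$ on $H^2$, and put $\zeta_i=e^{b_i}$. By
\eqref{eq:norm}, there is an integer $l$, independent of $D$, such that
$(\zeta_1\cdots\zeta_\rho)^{lD}p_D$ is a polynomial of degree at most $2lD$ in each
$\zeta_i$. It is bounded by $C_2^D$ on a fixed polydisc
$|\zeta_i-1|\le\delta<1$. By Cauchy's estimate, its coefficient of
$(\zeta-1)^\alpha$ is at most $C_2^D\delta^{-|\alpha|}$. Expanding in monomials
gives
\begin{equation}\label{eq:fixed}
|\langle a_1,\dots,a_k\rangle_\beta|\le(2lD+1)^\rho(2/\delta)^{2l\rho D}C_2^D\le C_3^D
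\qquad\text{when }\omega(\beta)=D.
\end{equation}

It remains to make this uniform in the insertions. Let $\beta\in\sB$, and let the
insertions be basis elements. If one of them is $1$, the invariant vanishes.
Otherwise, use the divisor axiom to add three copies of $\omega$, and then to
remove the original insertions of degree $2$. By \eqref{eq:norm}, this costs a
factor of at most $(C_4D)^k\le k!\,C_4^ke^D$, for a constant $C_4\geq1$. Only
finitely many lists of insertions remain, up to order. Indeed, each odd basis
element occurs at most once, and \eqref{eq:dim} then bounds the number of even
insertions of degree at least $4$. Apply \eqref{eq:fixed} to each of these lists.
The class $\beta=0$ contributes only finitely many non-zero invariants.
\end{proof}

\section{Mirror symmetry and polarized moduli}\label{sec:mirror}

In this section $X$ and $Y$ are homologically mirror. Embed $\psi^*Y$ in
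$\mathbb P^N$ by the complete linear system of a very ample line bundle $L$.

\subsection{The geometric model}

Let $\cZ$ be the open subscheme of the Hilbert scheme of $\mathbb P^N_\C$ which
parametrizes smooth connected $n$-folds with trivial canonical bundle, embedded by
a complete linear system, with the Hilbert polynomial of $\psi^*Y$. Then $\psi^*Y$
defines a point $\eta\in\cZ(\K_A)$.

We recall why $[\cZ/\PGL_{N+1}]$ is a smooth Deligne--Mumford stack. At any point,
a volume form identifies $T$ with $\Omega^{n-1}$ and $\cO$ with $\Omega^n$. By Hard
Lefschetz, contraction with $c_1(L)$ is then an isomorphism $H^0(T)\to H^1(\cO)$
and a surjection $H^1(T)\to H^2(\cO)$. The Atiyah sequence of $L$ shows that
stabilizers are finite, and that the Kodaira--Spencer map identifies the tangent
space of the stack with
\begin{equation}\label{eq:tangent}
\ker\bigl(H^1(T)\to H^2(\cO)\bigr).
\end{equation}
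The Kuranishi space is smooth, by the Bogomolov--Tian--Todorov theorem. The locus
in it to which $L$ extends is cut out by $h^{0,2}$ equations. Their differentials
are independent, by the surjectivity just noted. So the stack is smooth.

For a finite extension $\K$ of $\K_A$, write $Y_\K:=\psi^*Y\otimes\K$. Compose
$\cO\cC^{-1}$, the mirror equivalence, and the Hochschild--Kostant--Rosenberg (HKR)
map twisted by $\mathsf{td}^{1/2}$. This gives an isomorphism
\[
I\colon H\otimes\K\to\bigoplus_{i,j}H^i(Y_\K,\Omega^j).
\]
It sends $1$ to a volume form $\Omega_Y$, and restricts to
\begin{equation}\label{eq:H2}
H^2\otimes\K\cong H^0(\Omega^{n-2})\oplus H^1(\Omega^{n-1})\oplus H^2(\Omega^n).
\end{equation}
Let $\ell$ be multiplication by $c_1(L)$, and let $P\subset H^1(\Omega^{n-1})$ be
its kernel on the middle summand.

\begin{prop}\label{prop:geom}
There are an effective model $(R,\cA,\gamma)$ and a morphism $\Spec R\to\cZ$ taking
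$\gamma$ into the $\PGL_{N+1}(\K)$-orbit of $\eta$. For this model, the vectors
$I(\kappa_i)$ form a basis of $P$.
\end{prop}

\begin{proof}
Choose an \'etale chart $\Spec R\to[\cZ/\PGL_{N+1}]$ which covers the image of
$\eta$ and lifts to $\cZ$. After a finite extension, $\eta$ lifts to a point
$\gamma\colon R\to\K$ of the chart. We shrink the chart around $\gamma$ as needed.
Let $\cY\subset\mathbb P^N_R$ be the resulting family.

The bundle $\bigoplus_{j=0}^N\cO(j)$ split-generates the perfect complexes on
$\cY$. Its derived endomorphism algebra is smooth and proper over $R$, because
$\cY$ is. The cohomology of $\cO(j)$ for $j\ne0$ is locally free, by Kodaira
vanishing and Serre duality. The Hodge bundles are locally free and commute with
base change \cite{Del68}. So the algebra has locally free cohomology. By HKR and
triviality of the canonical bundle, its Hochschild homology and cohomology are
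locally free too. After shrinking, a minimal model $\cA$ satisfies
Definition~\ref{defn:model}.

Modulo $u$, the operator $u\nabla_{x_i}$ is the cap product with the categorical
Kodaira--Spencer class, up to sign. That class is the HKR image of the classical
class $\mathsf{KS}(\partial_{x_i})$ \cite[Proposition 4.1]{PS}. The twisted HKR
maps turn cap product into contraction \cite{CRV}, and the twist does not affect
$H^1(T)$ because $c_1=0$. These identities hold over the fraction field of $R$,
hence over $R$, since the modules involved are free. On the other hand,
\eqref{eq:DG} shows that $u\nabla_{y_i}(1)=-\kappa_i$ at the origin. Therefore
\[
I(\kappa_i)=\pm\,\iota_{\mathsf{KS}(\partial_{x_i})}\Omega_Y.
\]
By \eqref{eq:tangent}, these vectors form a basis of $P$. The model is effective
by Proposition~\ref{prop:compare}.
\end{proof}

By Proposition~\ref{prop:arc}, the $\PGL_{N+1}(\K)$-orbit of $\eta$ contains a point
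$\eta'\in\cZ(\K^{\an})$.

\begin{lem}\label{lem:descent}
The $\PGL_{N+1}(\K_A)$-orbit of $\eta$ contains a point of $\cZ(\K_A^{\an})$.
\end{lem}

\begin{proof}
Let $O\subset\cZ_{\K_A}$ be the orbit of $\eta$, a smooth locally closed
subvariety. Over $\K$ it becomes the orbit of $\eta'$. So its closure and its
boundary in the Hilbert scheme, with their reduced structures, are defined both
over $\K_A$ and over $\K^{\an}$. A closed subscheme of projective space has a
smallest field of definition. Hence $O$ is defined over
$\K_A\cap\K^{\an}=\K_A^{\an}$.

Apply Lemma~\ref{lem:ift}, with $s=Q$, to local equations for $O$ at $\eta$.
Substituting truncations of $w'(s)$ for $w'$, we see that $\eta$ is a $Q$-adic
limit of points of $O(\K_A^{\an})$. The orbit map $\PGL_{N+1}\to O$ is smooth. So by
Hensel's lemma $\PGL_{N+1}(\K_A)\cdot\eta$ is $Q$-adically open in $O(\K_A)$, and it
contains one of these points.
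\end{proof}

\subsection{The remaining directions}

When $H^2(Y,\cO_Y)\ne0$, polarized deformations of $Y$ account for only part of
$H^2(X)$. We now show that the Gromov--Witten invariants do not see the rest. The
tool is the autoequivalence $-\otimes L$.

\begin{lem}\label{lem:auto}
Suppose that $(X,\omega)$ is K\"ahler. Then $c:=I^{-1}\exp(\ell)I$ is the
$\K$-linear extension of a graded ring automorphism of $H$. It fixes $\omega$ and
$\int_X$, and its transpose fixes every $\beta\in\sB$.
\end{lem}

\begin{proof}
Under the twisted HKR map, $-\otimes L$ acts on Hochschild homology as
multiplication by $\mathrm{ch}(L)$ \cite[Theorem 1.2]{MS}. Apply
Proposition~\ref{prop:morita} to the corresponding Morita autoequivalence of
$\cF(X)_\K$, with $\nu_1=\nu_2=\nu^{\mathrm{big}}$. We obtain a substitution
$t\mapsto f(t)$ and a graded automorphism $\Psi$ of $H\otimes\K\power{t,u}$. The
automorphism $\Psi$ intertwines \eqref{eq:DG} with its pullback under $f$, and
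$\Psi\equiv c$ modulo $(t,u)$. Since $c$ is unipotent and graded, it is the
identity on $H^0$ and on $H^{2n}$.

Let $\Psi_0$ be the value of $\Psi$ at $t=0$ and $u=1$. It does not raise degree,
and it commutes with $\theta-\omega\star$. So $c':=J\Psi_0J^{-1}$ satisfies
$\theta c'=[\omega\cup,c']$. The operator $\mathrm{ad}(\omega\cup)$ is nilpotent.
Expanding in powers of $s$, we see that $c'$ is constant and commutes with
$\omega\cup$. By Hard Lefschetz and the representation theory of
$\mathfrak{sl}_2$, such an endomorphism does not lower degree. Then neither does
$\Psi_0=J^{-1}c'J$. Hence $\Psi_0$ preserves degree, and equals the degree-zero
part of $c'$. Thus $\Psi|_{t=0}=c$, and $c$ is constant.

Now let $\sE:=\sum t_a\partial_{t_a}$. We have
\[
u\,\sE\Psi=(\sE f\,\star_{f})\,\Psi-\Psi\,(t\,\star_t).
\]
Suppose that $\Psi\equiv c$ modulo $(t)^j$. In order $j$, the right side is
independent of $u$ and the left side is divisible by $u$. So both vanish in that
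order. By induction $\Psi=c$. Applying the equation to $1$ gives $\sE f=ct$, so
$f(t)=ct$. Compatibility with the operators $u\nabla_{t_a}$ now reads
\[
c(a_1\star_ta_2)=ca_1\star_{ct}ca_2 .
\]
At $Q=0$ and $t=0$, this says that $c$ is a ring automorphism. It fixes $\omega$,
since it commutes with $\omega\star$ and fixes $1$. Differentiating in $t$ gives
\[
\langle ca_1,\dots,ca_k\rangle(cb)=\langle a_1,\dots,a_k\rangle(b)
\qquad\text{for }b\in H^2.
\]
Distinct exponentials are linearly independent. So the transpose of $c$ permutes
each of the finite sets $\{\beta\in\sB:\omega(\beta)=D\}$. A vector fixed by a
positive power of a unipotent map is fixed by the map itself.
\end{proof}

\begin{prop}\label{prop:span}
Suppose that $(X,\omega)$ is K\"ahler, or that $H^2(Y,\cO_Y)=0$. Then, for the model
of Proposition~\ref{prop:geom}, the $\kappa_i$ span $(H^2/\sN)\otimes\K$.
\end{prop}

\begin{proof}
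Identify the two sides of \eqref{eq:H2} using $I$. We must show that
$P+\sN\otimes\K=H^2\otimes\K$. By Hard Lefschetz on $Y$, the map
$\ell^2\colon H^0(\Omega^{n-2})\to H^2(\Omega^n)\cong H^2(\cO)$ is an isomorphism.
If $H^2(Y,\cO_Y)=0$, it follows that $P=H^2\otimes\K$.

Otherwise $X$ is K\"ahler and $n\ge2$. On the space \eqref{eq:H2}, the operators
$c-\id$ and $\ell$ have the same kernel and the same image. The kernel is
$P\oplus H^2(\Omega^n)$, and the image contains $H^2(\Omega^n)$. By
Lemma~\ref{lem:auto}, the image lies in $\sN\otimes\K$. Therefore
\begin{equation}\label{eq:ker}
\ker(c-\id)\subset P+\sN\otimes\K.
\end{equation}

Consider the form $(a,b):=\int_Xa\cup b\cup\omega^{n-2}$ on $H^2$. It is
non-degenerate and $c$-invariant. For $\beta\in\sB$, define $\beta^\sharp\in H^2$ by
$(\beta^\sharp,b)=b\cdot\beta$. Let $U$ be the span of $\omega$ and all the
$\beta^\sharp$. Then $U^\perp\subset\sN$, and $U\subset\ker(c-\id)$ by
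Lemma~\ref{lem:auto}.

Each $\beta\in\sB$ is the class of a holomorphic curve, so $\beta^\sharp$ is a real
class of type $(1,1)$. Hence $U$ is the orthogonal sum of $\C\omega$ and the
complexification of a space of real primitive $(1,1)$-classes. By the
Hodge--Riemann relations, the form is non-degenerate on $U$. So
$H^2=U\oplus U^\perp$, and \eqref{eq:ker} completes the proof.
\end{proof}

\begin{thebibliography}{GHHPS}
\small

\bibitem[AMSY]{AMSY} M.~Alim, H.~Movasati, E.~Scheidegger and S.-T.~Yau,
\emph{Gauss--Manin connection in disguise: Calabi--Yau threefolds},
Comm. Math. Phys. 344 (2016).

\bibitem[Art]{Art} M.~Artin, \emph{On the solutions of analytic equations},
Invent. Math. 5 (1968).

\bibitem[Bar]{Bar} S.~Barannikov, \emph{Quantum periods, I. Semi-infinite
variations of Hodge structures}, Int. Math. Res. Not. (2001).

\bibitem[CL]{CL} E.~Coddington and N.~Levinson, \emph{Theory of ordinary
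differential equations}, McGraw-Hill, 1955.

\bibitem[CRV]{CRV} D.~Calaque, C.~Rossi and M.~Van den Bergh,
\emph{C\u{a}ld\u{a}raru's conjecture and Tsygan's formality},
Ann. of Math. 176 (2012).

\bibitem[Del68]{Del68} P.~Deligne, \emph{Th\'eor\`eme de Lefschetz et crit\`eres de
d\'eg\'en\'erescence de suites spectrales}, Publ. Math. IH\'ES 35 (1968).

\bibitem[Del97]{Del97} P.~Deligne, \emph{Local behavior of Hodge structures at
infinity}, in Mirror symmetry II, Amer. Math. Soc., 1997.

\bibitem[Gan]{Gan} S.~Ganatra, \emph{Automatically generating Fukaya categories and
computing quantum cohomology}, arXiv:1605.07702.

\bibitem[Get]{Get} E.~Getzler, \emph{Cartan homotopy formulas and the Gauss--Manin
connection in cyclic homology}, Israel Math. Conf. Proc. 7 (1993).

\bibitem[GHHPS]{GHHPS} S.~Ganatra, A.~Hanlon, J.~Hicks, D.~Pomerleano and
N.~Sheridan, \emph{Homological mirror symmetry for Batyrev mirror pairs},
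arXiv:2406.05272.

\bibitem[Giv]{Giv} A.~Givental, \emph{Equivariant Gromov--Witten invariants},
Int. Math. Res. Not. (1996).

\bibitem[GPS]{GPS} S.~Ganatra, T.~Perutz and N.~Sheridan, \emph{Mirror symmetry:
from categories to curve counts}, arXiv:1510.03839.

\bibitem[GS]{GS} S.~Ganatra and N.~Sheridan, \emph{The cyclic open--closed map and
variations of Hodge structures}, arXiv:2511.04498.

\bibitem[Iri07]{Iri07} H.~Iritani, \emph{Convergence of quantum cohomology by
quantum Lefschetz}, J. Reine Angew. Math. 610 (2007).

\bibitem[Iri26]{Iri26} H.~Iritani, \emph{Convergence of Gromov--Witten potentials by
localization}, arXiv:2611.41362.

\bibitem[Kon]{Kon} M.~Kontsevich, \emph{Homological algebra of mirror symmetry},
Proc. ICM (Z\"urich, 1994), Birkh\"auser, 1995.

\bibitem[LLYZ]{LLYZ} C.~Li, Z.~Liu, T.~Y.~Yu and C.~Zhang, \emph{Convergence and
semisimplicity of big quantum cohomology of flag varieties}, arXiv:2610.28418.

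\bibitem[McL]{McL} M.~McLean, \emph{Bounds for genus zero Gromov--Witten
invariants}, arXiv:2606.16997.

\bibitem[McS]{McS} D.~McDuff and D.~Salamon, \emph{$J$-holomorphic curves and
symplectic topology}, 2nd ed., Amer. Math. Soc., 2012.

\bibitem[Mil]{Mil} T.~Milanov, \emph{Convergence of the big $J$-function of a GKM
manifold}, arXiv:2611.23650.

\bibitem[Mor]{Mor} D.~Morrison, \emph{Mirror symmetry and rational curves on quintic
threefolds: a guide for mathematicians}, J. Amer. Math. Soc. 6 (1993).

\bibitem[MS]{MS} E.~Macr\`i and P.~Stellari, \emph{Infinitesimal derived Torelli
theorem for K3 surfaces}, Int. Math. Res. Not. (2009).

\bibitem[PoS]{PoS} D.~Pomerleano and P.~Seidel, \emph{The quantum connection and its
Fourier--Laplace transform}, preprint, 2023.

\bibitem[PS]{PS} T.~Perutz and N.~Sheridan, \emph{Automatic split-generation for the
Fukaya category}, arXiv:1510.03848.

\bibitem[RS]{RS} H.~Ruddat and B.~Siebert, \emph{Period integrals from wall
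structures via tropical cycles, canonical coordinates in mirror symmetry and
analyticity of toric degenerations}, Publ. Math. IH\'ES 132 (2020).

\bibitem[San]{San} F.~Sanda, \emph{Computation of quantum cohomology from Fukaya
categories}, Int. Math. Res. Not. (2021).

\bibitem[Sei08]{Sei08} P.~Seidel, \emph{Fukaya categories and Picard--Lefschetz
theory}, European Math. Soc., 2008.

\bibitem[Sei21]{Sei21} P.~Seidel, \emph{Fukaya $A_\infty$-structures associated to
Lefschetz fibrations. VIII}, arXiv:2106.00803.

\bibitem[She]{She} N.~Sheridan, \emph{Formulae in noncommutative Hodge theory},
J. Homotopy Relat. Struct. 15 (2020).

\bibitem[To\"e]{Toe} B.~To\"en, \emph{Anneaux de d\'efinition des dg-alg\`ebres
propres et lisses}, Bull. Lond. Math. Soc. 40 (2008).

\bibitem[Tu]{Tu} J.~Tu, \emph{A remark on the B-model comparison of Hodge
structures}, arXiv:2404.13805.

\bibitem[TV]{TV} B.~To\"en and M.~Vaqui\'e, \emph{Moduli of objects in
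dg-categories}, Ann. Sci. \'Ecole Norm. Sup. 40 (2007).

\bibitem[Zin]{Zin} A.~Zinger, \emph{The genus 0 Gromov--Witten invariants of
projective complete intersections}, Geom. Topol. 18 (2014).

\end{thebibliography}

\end{document}
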